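\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{zerocoro}{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\mathbf e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Ell}{\mathcal E\ell\ell}

\title{Change of Variables for the Elliptic Class of General Orbifolds}
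\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58J26, 14E16, 14A20.}

\begin{document}
\maketitle

\section{Introduction}

The two-variable elliptic genus of a complex manifold became known through
its rigidity under circle actions \cite{Hir}, \cite{Kri}. Totaro \cite{To}
later characterized it by its invariance under flops. It has since been
extended to singular varieties and to orbifolds.

The first extension rests on the change of variables formula of
Borisov--Libgober \cite{BL1}, \cite{BL2} and Wang \cite{Wan}. A Kawamata
log terminal (klt) pair $(X,\Delta)$ has an elliptic class, and
\begin{equation}\label{eq:cov}
 f_*\Ell(X',\Delta')=\Ell(X,\Delta)
\end{equation}
for a proper birational morphism $f$ with $K_{X'}+\Delta'=f^*(K_X+\Delta)$.
The proof uses the weak factorization theorem \cite{AKMW}.

The orbifold elliptic genus of an arbitrary compact complex orbifold was
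defined by Dong, Liu and Ma \cite{DLM}. For a finite group $G$ acting
effectively on a manifold $M$, Borisov and Libgober \cite{BL2} proved a
$G$-equivariant form of \eqref{eq:cov} and the McKay correspondence
\begin{equation}\label{eq:mckay}
 \mu_*\Ell_{orb}(M,\Delta,G)=\Ell(M/G,\Delta_{M/G}),
\end{equation}
where $\mu$ is the quotient map. Waelder \cite{Wae1} added a torus action.
These results concern global quotients, and the case of other orbifolds is
among the questions left open in \cite{BL2}. The corresponding problem for
Hodge numbers was solved by Yasuda \cite{Ya} by motivic integration.

Hattori \cite{Hat} also asked for a change of variables formula for
orbifolds, and he proved one for torus orbifolds and multi-fans. His
morphisms may change the orbifold structure, and his coefficients need not
satisfy any positivity condition. We shall keep both features and remove the
toric hypothesis.

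By an orbifold we mean a smooth irreducible separated Deligne--Mumford stack
of finite type over $\C$. Let $D=D_1+\dots+D_r$ be a simple normal crossing
divisor on an orbifold $X$. A parameter $\xi=(z;z_1,\dots,z_r)\in\C^{1+r}$ is
called admissible if no entry lies in the period lattice. For such $\xi$ we
define a class $\E(X,D,\xi)$ in the Chow group of the double inertia stack
$I^2X$. A birational morphism of pairs $f:(Y,E)\to(X,D)$ pulls parameters
back by the linear rule that governs log discrepancies.

\begin{theoA}
Let $f:(Y,E)\to(X,D)$ be a birational morphism of orbifold pairs, not
necessarily representable. If $\xi$ and $f^*\xi$ are admissible, then
\[ f_*\E(Y,E,f^*\xi)=\E(X,D,\xi)\quad\text{in } CH_*(I^2X). \]
The formula also holds equivariantly for any linear algebraic group.
\end{theoA}

\begin{zerocoro}
The formula \eqref{eq:cov} holds for all klt pairs on Deligne--Mumford
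stacks, and \eqref{eq:mckay} holds for every orbifold with trivial generic
stabilizer. $K$-equivalent proper orbifolds have the same orbifold elliptic
genus.
\end{zerocoro}

Admissibility only says that both sides are defined. Since the equality
takes place on $I^2X$, it holds on each twisted sector separately. Hattori's
theorem is obtained by taking toric orbifolds and summing over the sectors;
see Remark \ref{rema:toric}.

One would like to remove positivity for singular spaces too. In the toric
case Hattori proved independence of the triangulation without any such
condition \cite[\S9]{Hat}. The general statement would be that two log
resolutions of a $\Q$-Gorenstein variety give the same elliptic genus as soon
as all their log discrepancies are non-zero. This problem arises in
\cite{BL1}. For Batyrev's stringy $E$-function \cite{Bat} it was posed by
Veys \cite[Question I]{Ve2}; see also \cite[5.6]{Ve1}. The answer to both is
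negative.

\begin{theoB}
There is a normal projective variety $X$ of dimension $7$, with $K_X$ Cartier,
which has two log resolutions by smooth projective varieties such that all
log discrepancies are $-1$ or $2$, and the two stringy Euler numbers differ.
The two elliptic genera and the two stringy $E$-functions differ as well.
\end{theoB}

As in \cite{Hat} and \cite{Wae2}, we derive invariance from a vanishing
theorem of rigidity type. We apply it once, to an orbifold $W$ with a
$\C^*$-action which contains $X$ and $Y$ as disjoint divisors. This is a
stack version of W\l odarczyk's birational cobordism \cite{Wl}, \cite{AKMW}.
The elliptic class of $W$ depends on one more parameter $w$, its
push-forward to $I^2X$ vanishes, and its residue at $w=0$ gives the
difference of the two sides in Theorem A. We use resolution of singularities,
but not weak factorization, either for varieties or in the form for stacks
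due to Bergh, Harper and Rydh (see \cite{BR}). Non-algebraic orbifolds and
fields of positive characteristic are not treated.

Section 2 collects what we need about stacks. The elliptic class is defined
in Section 3, and the vanishing theorem is proved in Section 4. The cobordism
is built in Section 5. Theorem A is proved in Section 6 as Theorem
\ref{theo:main}, and the Corollary in Section 7. Section 8, which can be read
directly after Section 3, contains the proof of Theorem B.

\section{Preliminaries}

We put $\T=\C^*$ and $\e(x)=e^{2\pi\sqrt{-1}x}$. Apart from quotients by
$\T$, all stacks are separated Deligne--Mumford stacks of finite type over
$\C$. The generic stabilizer need not be trivial. A morphism is birational if
it is an isomorphism over a dense open substack. The coarse space of $X$ is
written $\bar X$. The Chow group $CH_*(X)$ is taken with complex
coefficients, so that it is covariant for all proper morphisms \cite{Vi}. On
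a smooth stack we identify a polynomial in Chern classes with its value on
the fundamental class.

The \emph{double inertia stack} $I^2X$ classifies triples $(x,g_1,g_2)$ where
$g_1,g_2$ are commuting automorphisms of $x$. Over a chart $[V/G]$ with $G$
finite it is
\[ \Bigl[\Bigl(\coprod_{g_1g_2=g_2g_1}V^{g_1,g_2}\Bigr)\Big/G\Bigr]. \]
Thus it is finite over $X$, and smooth if $X$ is smooth. A proper morphism
$f:Y\to X$ induces a proper morphism $I^2Y\to I^2X$, whose push-forward is
again written $f_*$. The pull-back to $I^2X$ of a vector bundle $V$ on $X$
splits as
\[ \bigoplus_{\lambda\in(\Q/\Z)^2}V_\lambda, \]
where $g_k$ acts on $V_\lambda$ by $\e(\lambda_k)$. The functors
$V\mapsto V_\lambda$ are exact. If $X$ is smooth, $(T_X)_0$ is the tangent
bundle of $I^2X$.

A \emph{pair} $(X,D)$ consists of an orbifold $X$ and a simple normal
crossing (snc) divisor $D=D_1+\dots+D_r$. This means that the irreducible
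components $D_j$ are smooth and meet transversally. Let $Q\to X$ be the
principal $\T^r$-bundle of the $\OO(D_j)$. Its tangent bundle descends to a
bundle $\mathcal A$ on $X$, and the equations of the $D_j$ define a smooth map
$Q\to\C^r$. This gives exact sequences of vector bundles
\begin{equation}\label{eq:atiyah}
\begin{gathered}
 0\to\OO^r\to\mathcal A\to T_X\to0,\\
 0\to T_X(-\log D)\to\mathcal A\to\textstyle\bigoplus_j\OO(D_j)\to0 .
\end{gathered}
\end{equation}
They are equivariant if $\T$ acts on the pair.

\begin{defi}
A \emph{birational morphism of pairs} $f:(Y,E)\to(X,D)$ is a proper morphism
for which there is a dense open $U\subset X\setminus D$ such that
$f^{-1}(U)=Y\setminus E$ and $f^{-1}(U)\to U$ is an isomorphism.
\end{defi}

Logarithmic forms pull back to logarithmic forms. Hence there are integers
$a_i,m_{ij}\geq0$ with
\begin{equation}\label{eq:am}
 K_Y+E=f^*(K_X+D)+\sum_ia_iE_i,\qquad f^*D_j=\sum_im_{ij}E_i ,
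\end{equation}
where $a_i$ is the order of $f^*(\omega_X(D))\to\omega_Y(E)$ along $E_i$.
The second part of the next lemma is a relative form of an observation of
Reichstein and Youssin, cf. \cite[Theorem C]{BR}.

\begin{lemm}\label{lemm:basic}
Let $f:(Y,E)\to(X,D)$ be a birational morphism of pairs.
\begin{enumerate}
\item For each $i$, one of the numbers $a_i,m_{i1},\dots,m_{ir}$ is positive.
\item Let $g$ be an automorphism of a point $y$ of $Y$. If $f(g)=1$ and $g$
acts trivially on the fibre of every $\OO(E_i)$, then $g=1$.
\end{enumerate}
\end{lemm}

\begin{proof}
If all $m_{ij}$ vanish, a general point of $E_i$ is mapped outside $D$. There
a generator of $\omega_X(D)$ pulls back to a regular form, so $a_i\geq1$.

For (ii), let $S$ be the component through $(y,g)$ of the inertia stack of
$Y$. It is smooth with tangent space $(T_yY)^g$. The equivariant surjection
$T_yY\to\bigoplus_{E_i\ni y}\OO(E_i)|_y$ remains surjective on
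$g$-invariants. So $S$ does not lie over any $E_i$, and it has a point over
$Y\setminus E$. The conditions $g=1$ and $f(g)=1$ are open and closed on the
inertia stack, and they are equivalent over $Y\setminus E$. Therefore $g=1$.
\end{proof}

We shall use three known results.

\smallskip
(R) \emph{Resolution} \cite[Theorems 1.1.6 and 1.1.13]{Te}. Let $M$ be an
integral stack, $C\subsetneq M$ a closed subset, and $M^\circ\supset M\setminus C$
an open substack such that $(M^\circ,C\cap M^\circ)$ is a pair. There is a
sequence of blow-ups $M'\to M$ with centres over $C$, which is an isomorphism
over $M^\circ$, such that $M'$ is smooth and the preimage of $C$ is an snc
divisor. It is equivariant if $\T$ acts on the data. (The cited theorem is
applied after blowing up $M\setminus M^\circ$ and the components of $C$, so
that they become Cartier divisors.)

\smallskip
(C) \emph{Chow's lemma} \cite[\S5.7]{RG}. Let $\bar Y\to\bar X$ be a proper
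morphism of integral algebraic spaces which is an isomorphism over a dense
open $\bar U$. There is an ideal on $\bar X$, trivial on $\bar U$, whose
blow-up dominates $\bar Y$.

\smallskip
(L) \emph{Localization} \cite[\S5.3]{Kre}. Let $\T$ act on a smooth stack
$S$. The fixed locus $\iota:Z\to S$ is a smooth closed substack. After
composing the action with a suitable power map $\T\to\T$, the action on $Z$
is trivial, so that $[Z/\T]=Z\times B\T$. The normal bundle $N$ is the part
of $T_S|_Z$ of non-zero weight. Every equivariant Chow class $\gamma$
satisfies $\gamma=\iota_*(\iota^*\gamma/e(N))$ once the equivariant parameter
$t$ is inverted.

\section{Orbifold elliptic class of a pair}

Fix $\tau$ in the upper half plane and put $\Lambda=\Z+\Z\tau$. Let
$\theta(x)=\theta(x,\tau)$ be the odd Jacobi theta function, which has simple
zeros exactly on $\Lambda$. The Kronecker function
\[ F(x,z)=\frac{\theta'(0)\,\theta(x+z)}{\theta(x)\,\theta(z)} \]
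has residue $1$ at $x=0$ and at $z=0$, and it satisfies
\begin{equation}\label{eq:period}
 F(x+1,z)=F(x,z),\qquad F(x+\tau,z)=\e(-z)F(x,z).
\end{equation}
Consequently
\[ F_\lambda(x,z)=\e(\lambda_1z)\,F(x+\lambda_1\tau-\lambda_2,z) \]
depends only on the class of $\lambda$ in $(\Q/\Z)^2$. For a vector bundle $V$
on an orbifold $X$ and $z\notin\Lambda$ we define a class on $I^2X$ by
\[ \Psi_z(V)=\prod_{x\in V_0}xF(x,z)\cdot
 \prod_{\lambda\neq0}\ \prod_{x\in V_\lambda}F_\lambda(x,z). \]
Here $x\in V_\lambda$ runs over the Chern roots, and each factor is expanded
as a power series in $x$. The class $\Psi_z$ is multiplicative in exact
sequences, and $\Psi_z(\OO)=1$.

\begin{defi}
Let $(X,D)$ be a pair. A parameter $\xi=(z;z_1,\dots,z_r)$ is
\emph{admissible} if no entry lies in $\Lambda$. The \emph{orbifold elliptic
class} is
\[ \E(X,D,\xi)=\Psi_z\bigl(T_X(-\log D)\bigr)\prod_{j=1}^r\Psi_{z_j}(\OO(D_j))
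 \in CH_*(I^2X). \]
If $X$ is proper, its degree $\varphi(X,D,\xi)$ is the \emph{orbifold
elliptic genus}.
\end{defi}

The class is a holomorphic function of the admissible parameter $\xi$, with
values in a finite dimensional subspace of $CH_*(I^2X)$. For a birational
morphism of pairs we put, in the notation of \eqref{eq:am},
\begin{equation}\label{eq:pull}
 f^*\xi=(z;z_1',z_2',\dots),\qquad z_i'=a_iz+\sum_jm_{ij}z_j .
\end{equation}
Then $(fg)^*=g^*f^*$. By Lemma \ref{lemm:basic} (i), $f^*\xi$ is admissible
for $\xi$ in a dense open set.

\begin{rema}\label{rema:BL}
By \eqref{eq:atiyah}, for general $z$,
\[ \E(X,D,\xi)=\Psi_z(T_X)\prod_j
 \frac{\Psi_{z_j}(\OO(D_j))}{\Psi_z(\OO(D_j))}. \]
Take $X=[M/G]$ and $z_j=d_jz$. Then the push-forward of this class to $X$ is
the class of \cite{BL2} for the divisor $\sum(1-d_j)D_j$, up to the
substitution $z\mapsto-z$, a rescaling of the grading, and a factor depending
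only on $z$, $\tau$ and $\dim X$. For $D=\emptyset$ and proper $X$, its degree
is in the same sense the genus of \cite{DLM}.
\end{rema}

\begin{lemm}\label{lemm:res}
Let $\iota:B\to X$ be a smooth divisor in an orbifold. Then
\[ \Psi_w(\OO(B))=1+\iota_*\gamma(w), \]
where $\gamma(w)\in CH_*(I^2B)$ has a simple pole at $w=0$ with residue
$[I^2B]$.
\end{lemm}

\begin{proof}
We have $I^2B=I^2X\times_XB$. Let $S$ be a component of $I^2X$, and let
$\lambda$ and $x$ be the index and the first Chern class of $\OO(B)$ on $S$.
If $\lambda\neq0$, the canonical section of $\OO(B)$ vanishes on $S$, because
it is invariant under $g_1,g_2$. So $S$ is a component of $I^2B$, and we take
$\gamma=F_\lambda(x,w)-1$ on it. If $\lambda=0$, the surjection
$T_X|_B\to\OO(B)|_B$ remains surjective on $(T_X)_0$. So the section cuts out
$S\times_XB$ transversally, and we take $\gamma=F(x,w)-1/x$ there. Both power
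series have a simple pole at $w=0$ with residue $1$.
\end{proof}

Let $(Y,E)$ be a pair with $Y$ a projective variety of dimension $n$, and let
$d_i$ be non-zero numbers. Write
$E_J^\circ=\bigcap_{i\in J}E_i\setminus\bigcup_{i\notin J}E_i$. The
\emph{stringy Euler number} is
\[ e_{st}=\sum_J\chi(E_J^\circ)\prod_{i\in J}\frac1{d_i}. \]
As $z\to0$, the series $zxF(zx,dz)$ tends to $1+x/d$. The logarithmic
Gauss--Bonnet formula, applied to each intersection of the $E_i$, therefore
gives
\begin{equation}\label{eq:euler}
 \lim_{z\to0}z^n\varphi\bigl(Y,E,(z;d_iz)\bigr)
 =\int_Yc\bigl(T_Y(-\log E)\bigr)\prod_i\Bigl(1+\frac{E_i}{d_i}\Bigr)=e_{st}.
\end{equation}

\section{A relative vanishing theorem}

Let $\T$ act on a pair $(W,B)$. By (L) we may assume that the action on the
fixed locus $Z$ is trivial. For a parameter $\eta=(z;w_1,w_2,\dots)$ consider
the locally constant function
\begin{equation}\label{eq:c}
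 c(\eta)=z\cdot\operatorname{wt}\det T_W(-\log B)
 +\sum_iw_i\cdot\operatorname{wt}\OO(B_i)
\end{equation}
on $Z$, where wt is the weight of $\T$ on the fibre.

\begin{theo}\label{theo:vanish}
Let $p:W\to X$ be a proper $\T$-invariant morphism and let $\eta$ be
admissible. If $c(\eta)$ is a constant $c\notin\Lambda$, then
$p_*\E(W,B,\eta)=0$ in $CH_*(I^2X)$.
\end{theo}

The proof follows the pattern of the rigidity theorems in \cite{BT},
\cite{Hir}, \cite{Kri}, \cite{DLM} and \cite{Hat}. A fixed point sum is
quasi-periodic, and it is regular at a torsion point because it is there the
fixed point sum of another space.

\begin{proof}
On $I^2Z$ an equivariant bundle $V$ splits into summands $V_{\lambda,k}$,
where $\lambda$ is as before and $k\in\Z$ is the weight of $\T$. Consider all
quadruples $(x,\lambda,k,y)$ in which $x$ is a non-equivariant Chern root of
$V_{\lambda,k}$, and $(V,y)$ is $(T_W(-\log B),z)$ or one of the
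$(\OO(B_i),w_i)$. On every component of $I^2Z$ we have $\sum ky=c$. Put
\[ \F(t)=p_*\Bigl(\prod_{(\lambda,k)=(0,0)}xF(x,y)
 \prod_{(\lambda,k)\neq(0,0)}F_\lambda(x+kt,y)\Bigr), \]
the push-forward being from $I^2Z$ to $I^2X$. The roots $x$ are nilpotent. So
$\F$ is a meromorphic function of $t\in\C$ with values in a finite
dimensional space, and its poles lie in $\Q+\Q\tau$. By \eqref{eq:period},
\begin{equation}\label{eq:Fperiod}
 \F(t+1)=\F(t),\qquad\F(t+\tau)=\e(-c)\F(t).
\end{equation}

Let $\nu\in\Q^2$. We show that $\F$ is regular at $t_\nu=\nu_1\tau-\nu_2$.
Let $S_\nu$ be the stack of triples consisting of a point of $W$ and commuting
automorphisms $g_1,g_2$ of its image in $[W/\T]$ which lie over
$\e(\nu_1),\e(\nu_2)\in\T$. Thus $S_0=I^2W$. If $n\nu\in\Z^2$, then $S_\nu$ is
the pull-back, by the \'etale map $W\to[W/\mu_n]$, of an open and closed
substack of $I^2[W/\mu_n]$. So $S_\nu$ is smooth and finite over $W$,
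equivariant bundles on $W$ split on it into eigenbundles of $(g_1,g_2)$, and
its tangent bundle is the invariant part of $T_W$. By definition $S_\nu$ is
pulled back from a stack over $[W/\T]$, so $\T$ acts on $S_\nu$ and on these
eigenbundles. The morphism $[W/\T]\to X$ induces a proper invariant morphism
$p_\nu:S_\nu\to I^2X$.

Define a class $\E_\nu$ on $S_\nu$ by the formula for $\E(W,B,\eta)$, using
these eigenbundles and their equivariant Chern roots. Then $p_{\nu*}\E_\nu$
lies in $CH_*(I^2X)[[t]]$. We compute it by applying (L) in each degree.

The fixed locus of $S_\nu$ is the preimage of $Z$. Since
$[Z/\T]=Z\times B\T$, it is identified with $I^2Z$. Under this identification
$p_\nu$ is the map induced by $p$, because a homomorphism from $\T$ to a finite
group is trivial. The summand $V_{\lambda,k}$ lies in the eigenbundle of index
$\lambda+k\nu$, and its equivariant roots are $x+kt$. The normal bundle is the
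sum of the $(T_W)_{\lambda,k}$ with $k\neq0$ and $\lambda+k\nu=0$. By
\eqref{eq:atiyah} its Euler class is the product of the $x+kt$ over the
quadruples with $k\neq0$ and $\lambda+k\nu=0$. These quadruples contribute
$(x+kt)F(x+kt,y)$ to $\E_\nu$, so the Euler class cancels and
\[ p_{\nu*}\E_\nu=p_*\Bigl(\prod_{(\lambda,k)=(0,0)}xF(x,y)
 \prod_{(\lambda,k)\neq(0,0)}F_{\lambda+k\nu}(x+kt,y)\Bigr) \]
as Laurent series in $t$. Now
$F_{\lambda+k\nu}(x+kt,y)=\e(\nu_1ky)F_\lambda(x+k(t+t_\nu),y)$. Hence
\[ p_{\nu*}\E_\nu=\e(\nu_1c)\,\F(t+t_\nu). \]
The left side has no negative powers of $t$, so $\F$ is regular at $t_\nu$.
The case $\nu=0$ also gives $\F(0)=p_*\E(W,B,\eta)$.

Thus $\F$ is entire, and it has a Fourier expansion $\sum_m\F_m\e(mt)$. By
\eqref{eq:Fperiod} we have $(\e(m\tau)-\e(-c))\F_m=0$. Since $c\notin\Lambda$,
every $\F_m$ is zero.
\end{proof}

\section{A cobordism for a birational morphism}

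Let $f:(Y,E)\to(X,D)$ be a birational morphism of pairs, with $U$ as in
Section 2. Every effective divisor $A$ on $Y$ has a multiple which descends
to a Cartier divisor on $\bar Y$. We call $A$ \emph{$f$-negative} if it is
supported in $E$ and the ideal sheaf of this Cartier divisor is ample over
$\bar X$. We call $f$ \emph{projective} if an $f$-negative divisor exists.

\begin{lemm}\label{lemm:chow}
There is a birational morphism of pairs $g:(Y',E')\to(Y,E)$ such that $g$ and
$fg$ are projective.
\end{lemm}

\begin{proof}
By (C) there is an ideal $\fa$ on $\bar X$, trivial on $\bar U$, whose blow-up
$X'$ dominates $\bar Y$. Blow up $\fa\OO_Y$ and apply (R) to the preimage of
$E$. We obtain $g:(Y',E')\to(Y,E)$ with $\fa\OO_{Y'}=\OO(-A'')$ for a divisor
$A''$ supported in $E'$. Since $g$ is a sequence of blow-ups with centres
over $E$, some positive combination $A'$ of their exceptional divisors is
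$g$-negative. The map $\bar Y'\to\bar Y$ factors through $X'$, so $-A'$ is also
ample over $X'$. The sheaf $\fa\OO_{X'}$ is ample over $\bar X$. Hence
$A'+mA''$ is $fg$-negative for large $m$.
\end{proof}

Let $\T$ act on $\PP^1$ by scaling the affine coordinate $s$. On
$P=X\times\PP^1$ put
\[ X_0=X\times\{0\},\quad X_\infty=X\times\{\infty\},\quad
 D_P=D\times\PP^1+X_0+X_\infty . \]

\begin{prop}\label{prop:cob}
Suppose that $f$ is projective. There is a $\T$-equivariant birational
morphism of pairs $\pi:(W,B)\to(P,D_P)$, with $B$ the reduced preimage of $D_P$,
which has the following properties.
\begin{enumerate}
\item $\pi$ is an isomorphism over the complement of $(X\setminus U)\times\{0\}$.
\item $W$ contains as an open substack the total space $\rho:L\to Y$ of
$\OO_Y(-A)$, for an effective divisor $A$ with support $E$. On $L$ we have
$\pi=(f\rho,s)$, where $s$ is the function given by $\OO_Y(-A)\subset\OO_Y$.
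\end{enumerate}
\end{prop}

\begin{proof}
We use the following construction. Let $M$ be a normal integral stack,
$\fa_0,\dots,\fa_l$ non-zero ideals, and $N$ a positive integer. Blow up the
product of the ideals, take the $N$-th root stack of each of the resulting
Cartier divisors $V(\fa_i)$, and normalize. Call the result $R(M;\fa_i)$. It
is proper over $M$, and it is isomorphic to $M$ where all $\fa_i$ are trivial.
Each $\fa_i$ becomes $\OO(-NC_i)$ on it, for an effective Cartier divisor $C_i$.
A dominant morphism from a normal integral stack to $M$ with the same
property lifts to $R(M;\fa_i)$, uniquely up to unique isomorphism. This
follows from the universal properties of the three steps.

We first present $Y$ in this way. Let $H$ be $f$-negative, write
$E=E_1+\dots+E_l$, and put
\[ A=A_0=mH+E,\qquad A_i=A_0-E_i\quad(1\leq i\leq l). \]
For large $m$ all $A_i$ are $f$-negative. Choose $N$ such that each $NA_i$
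descends to a Cartier divisor on $\bar Y$ whose ideal sheaf is very ample over
$\bar X$. The direct image $\bar\fa_i$ of this sheaf is an ideal of
$\OO_{\bar X}$, because $\bar X$ is normal. Put $\fa_i=\bar\fa_i\OO_X$. Then
$\fa_i$ is trivial on $U$ and $\fa_i\OO_Y=\OO(-NA_i)$. So we get a proper
birational morphism $Y\to R(X;\fa_i)$.

This morphism is injective on points, since $\bar Y$ embeds in the blow-up of
$\bar\fa_0$, to which $R(X;\fa_i)$ maps. An automorphism which it kills is
killed by $f$, and acts trivially on all $\OO(A_i)$, as these are pulled back
from $R(X;\fa_i)$. It then acts trivially on all $\OO(E_i)$, and so it is
trivial by Lemma \ref{lemm:basic} (ii). The morphism is therefore
representable and finite. Its target is normal, and we conclude that
\[ Y\cong R(X;\fa_i). \]

Now let $\fb_i=\fa_i\OO_P+\OO_P(-NX_0)$ and $W_0=R(P;\fb_i)$. The ideals
$\fb_i$ are invariant, so $\T$ acts on $W_0$. They are trivial outside
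$(X\setminus U)\times\{0\}$. Let $W_1\subset W_0$ be the open substack on which
$s\neq\infty$ and $\fa_i\OO=\fb_i\OO$ for all $i$. We claim that $W_1\cong L$.

On $W_1$ we have $\fa_i\OO=\OO(-NC_i)$, which gives a morphism
$W_1\to R(X;\fa_i)=Y$ pulling $A_i$ back to $C_i$. Moreover $s^N$ lies in
$\OO(-NC_0)$, so $s$ lies in $\OO(-C_0)$ by normality. This section lifts the
morphism to $L$. Conversely, on $L$ we have
$s^N\in\rho^*\OO(-NA_0)\subset\rho^*\OO(-NA_i)$. Hence
$\fb_i\OO_L=\fa_i\OO_L=\rho^*\OO(-NA_i)$, and $(f\rho,s)$ lifts to $L\to W_1$.
The two morphisms are mutually inverse by the uniqueness of lifts.

Locally on $L$ we have $s=\alpha s'$, where $\alpha$ is an equation of $A$ and
$s'$ is a fibre coordinate. So the preimage of $D_P$ in $L$ is the union of
the zero section and $\rho^{-1}(E)$, which is an snc divisor. We obtain $W$ by
applying (R) to $W_0$ and the preimage of $D_P$, with
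$M^\circ=L\cup\{s\neq0\}$. This open substack contains $U\times\PP^1$, so (i)
holds.
\end{proof}

\section{Invariance of the orbifold elliptic class under push-forward}

\begin{theo}\label{theo:main}
Let $f:(Y,E)\to(X,D)$ be a birational morphism of pairs. If $\xi$ and $f^*\xi$
are admissible, then
\begin{equation}\label{eq:main}
 f_*\E(Y,E,f^*\xi)=\E(X,D,\xi)\quad\text{in }CH_*(I^2X).
\end{equation}
If a linear algebraic group $G$ acts on both pairs, preserving each component
of $D$ and $E$, and $f$ is equivariant, then \eqref{eq:main} holds in every
degree of the equivariant Chow group.
\end{theo}

\begin{proof}
By continuity it suffices to treat $\xi$ in a dense open set. If the formula
holds for $g$ and $fg$, then for general $\xi$
\[ f_*\E(Y,E,f^*\xi)=f_*g_*\E(Y',E',g^*f^*\xi)=\E(X,D,\xi). \]
By Lemma \ref{lemm:chow} we may therefore assume that $f$ is projective.

Take $\pi:(W,B)\to(P,D_P)$ from Proposition \ref{prop:cob} and let $p:W\to X$
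be the projection. The zero section $B_0\cong Y$ of $L$ is proper over $X$, so
it is closed in $W$. It is a component of $B$, and so is
$B_\infty=\pi^{-1}(X_\infty)\cong X$. Extend $\xi$ to a parameter $\xi_w$ of
$(P,D_P)$ by assigning $w$ to $X_0$ and $-w$ to $X_\infty$. Put
$\eta_w=\pi^*\xi_w$. Its entry at a component $B_i$ has the form
\[ \ell_i(\xi)+n_iw , \]
where $\ell_i$ is a linear form and $n_i$ is the order of $s$ along $B_i$.

We determine these entries as far as we need them. At $B_\infty$ the entry is
$-w$, and at the strict transform of $D_j\times\PP^1$ it is $z_j$. Let $\omega$
be a local generator of $\omega_X(D)$. On $L$, with $s=\alpha s'$ as above,
\[ \pi^*\Bigl(\omega\wedge\frac{ds}s\Bigr)=\rho^*f^*\omega\wedge\frac{ds'}{s'} . \]
So the entry at $B_0$ is $w$, and at the closure of $\rho^{-1}(E_i)$ the
linear form is the entry $z_i'$ of $f^*\xi$.

We claim that $\ell_i\neq0$ unless $B_i$ is $B_0$ or $B_\infty$. It remains to
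consider components over $X_0$. Suppose that $\ell_i=0$ for such a component.
By \eqref{eq:pull}, $p$ maps a general point of $B_i$ outside $D$, and
$p^*\omega\wedge ds/s$ generates $\omega_W(B)$ at that point. The residue of
this form along $B_i$ is $\pm n_i\,p^*\omega|_{B_i}$, which is thus non-zero.
So $B_i$ dominates $X$, and $B_i=B_0$ by Proposition \ref{prop:cob} (i).

Fix an admissible $\xi$ such that all the non-zero forms $\ell_i$ take values
outside $\Lambda$. Then $\eta_w$ is admissible for small $w\neq0$. The
relations \eqref{eq:am} for $\pi$ are isomorphisms of equivariant line
bundles. Together with \eqref{eq:pull} they show that the function
$c(\eta_w)$ of \eqref{eq:c} is the pull-back of $c(\xi_w)$. On the fixed locus
of $P$ the only non-zero weights that enter are those of $\OO(X_0)$ along $X_0$
and of $\OO(X_\infty)$ along $X_\infty$. They are $m$ and $-m$, where $m\neq0$
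depends on the power map chosen in (L). So $c(\eta_w)$ is the constant $mw$,
and Theorem \ref{theo:vanish} gives
\begin{equation}\label{eq:zero}
 p_*\E(W,B,\eta_w)=0\quad\text{for small }w\neq0 .
\end{equation}

Write
\[ \E(W,B,\eta_w)=\Gamma(w)\,\Psi_w(\OO(B_0))\,\Psi_{-w}(\OO(B_\infty)). \]
By the claim, $\Gamma(w)$ is holomorphic at $w=0$. The bundle $\OO(B_\infty)$
is trivial on $B_0$. Hence Lemma \ref{lemm:res} gives
\[ \Psi_w(\OO(B_0))\,\Psi_{-w}(\OO(B_\infty))
 =1+\iota_{0*}\gamma_0(w)+\iota_{\infty*}\gamma_\infty(-w), \]
where $\iota_0,\iota_\infty$ are the inclusions. We have $p\iota_0=f$ and
$p\iota_\infty=\mathrm{id}$. So the residue of \eqref{eq:zero} at $w=0$ is
\[ f_*\iota_0^*\Gamma(0)-\iota_\infty^*\Gamma(0)=0 . \]
The restriction of $T_W(-\log B)$ to $B_0$ is an extension of $T_Y(-\log E)$
by $\OO$. The other components of $B$ which meet $B_0$ cut out the $E_i$, and
their entries at $w=0$ are the $z_i'$. Therefore
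$\iota_0^*\Gamma(0)=\E(Y,E,f^*\xi)$. In the same way
$\iota_\infty^*\Gamma(0)=\E(X,D,\xi)$. This proves \eqref{eq:main}.

In any fixed degree, equivariant Chow groups are computed on
$X_V=(X\times V)/G$, where $V$ is a suitable open subset of a representation
and $V\to V/G$ is a principal bundle over a smooth variety \cite{EG}. The
morphism $(Y_V,E_V)\to(X_V,D_V)$ is a birational morphism of pairs with the
same numbers $a_i,m_{ij}$, and $I^2(X_V)=(I^2X)_V$. The elliptic classes of
these two pairs are the equivariant classes multiplied by the pull-back of
$\Psi_z(T_{V/G})$, which is invertible. So the equivariant formula follows
from \eqref{eq:main}.
\end{proof}

\begin{rema}\label{rema:toric}
The main theorem of \cite{Hat} is an identity which is checked on each maximal
cone of a multi-fan. So it reduces to a subdivision of one simplicial cone. A
simplicial fan with edge vectors defines a toric orbifold $X$, whose
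equivariant Chow ring is the Stanley--Reisner ring, with generators $x_i$. For
the toric boundary $D$, the bundle $T_X(-\log D)$ is equivariantly trivial.
Hence the push-forward of $\E(X,D,\xi)$ from $I^2X$ to $X$ is
\[ \sum_{(g_1,g_2)}\prod_ix_iF_{\lambda_i}(x_i,z_i), \]
where $\lambda_i$ is the index of $\OO(D_i)$ on the sector $(g_1,g_2)$. With
$z_i=d_i\sigma$, and $x_i$ replaced by $-x_i/2\pi\sqrt{-1}$, this is Hattori's
class $\hat{\mathcal E}_{st}$. If the new edge vectors are integral combinations
of the old ones, the subdivision gives a birational morphism of pairs with
all $a_i=0$, and Theorem \ref{theo:main} gives his formula. In general one
multiplies the new vectors by a suitable integer. The resulting orbifold maps
to both of the given ones, and one applies the theorem twice.
\end{rema}

\section{Generalization to log terminal pairs}

Let $X$ be a normal integral stack and $\Delta$ a $\Q$-divisor such that
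$K_X+\Delta$ is $\Q$-Cartier. A \emph{resolution} of $(X,\Delta)$ is a pair
$(Y,E)$ with a proper morphism $f:Y\to X$ such that $Y\setminus E=f^{-1}(U)$ is
isomorphic to a dense open $U\subset X\setminus\operatorname{Supp}\Delta$.
Resolutions exist by (R). The \emph{log discrepancies} $d_i$ are defined by
\[ K_Y+E=f^*(K_X+\Delta)+\sum_id_iE_i . \]
Any two resolutions receive birational morphisms of pairs from a third. To
see this, apply (R) to the closure of a common $U$ in their fibre product
over $X$. Under such a morphism the parameter $(z;d_iz)$ pulls back to the
parameter given by the new log discrepancies, by \eqref{eq:am}. The pair
$(X,\Delta)$ is klt if all $d_i$ are positive. This does not depend on the
resolution, by Lemma \ref{lemm:basic} (i) and because the strict transform of
$E_i$ has a positive multiple of $d_i$ as its log discrepancy.

\begin{theo}\label{theo:klt}
Let $(X,\Delta)$ be klt. The meromorphic function of $z$
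\[ \E(X,\Delta;z)=f_*\E\bigl(Y,E,(z;d_iz)\bigr)\in CH_*(I^2X) \]
does not depend on the resolution. If $h:X'\to X$ is a proper birational
morphism of normal stacks and $K_{X'}+\Delta'=h^*(K_X+\Delta)$, then
\[ h_*\E(X',\Delta';z)=\E(X,\Delta;z). \]
\end{theo}

\begin{proof}
On every resolution the parameter $(z;d_iz)$ is admissible for general $z$.
So Theorem \ref{theo:main} compares two resolutions with a third one that
dominates them. For the second statement, take a resolution of $(X',\Delta')$
whose open set $U$ is so small that it is also a resolution of $(X,\Delta)$.
The log discrepancies are the same for both.
\end{proof}

For a variety $X$ this is the singular elliptic class of \cite{BL2}, normalized
as in Remark \ref{rema:BL}. For an orbifold with $\operatorname{Supp}\Delta$
snc, the identity is a resolution, and the class is given by the formula of
Section 3. For proper $X$ we write $\varphi(X,\Delta;z)$ for the degree.

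\begin{coro}\label{coro:mckay}
Let $X$ be an orbifold with trivial generic stabilizer, $\mu:X\to\bar X$ its
coarse space, and $(X,\Delta)$ a klt pair. Define $\bar\Delta$ by
$K_X+\Delta=\mu^*(K_{\bar X}+\bar\Delta)$. Then
\[ \mu_*\E(X,\Delta;z)=\E(\bar X,\bar\Delta;z). \]
If $V$ is a complete $n$-dimensional variety with quotient singularities, then
$\theta(z)^n\varphi(V,0;z)$ is an entire function of $z$.
\end{coro}

\begin{proof}
The morphism $\mu$ is proper and birational, which gives the formula. The
variety $V$ is the coarse space of an orbifold $X$ with trivial stabilizers in
codimension one \cite{Vi}. So $\varphi(V,0;z)$ is the degree of $\Psi_z(T_X)$,
whose only denominator involving $z$ is $\theta(z)^n$.
\end{proof}

\begin{coro}
Let $X_1,X_2$ be proper orbifolds which are $K$-equivalent, that is, there are
proper birational morphisms $Y\to X_k$ from an orbifold with
$K_{Y/X_1}=K_{Y/X_2}$. Then $X_1$ and $X_2$ have the same orbifold elliptic
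genus.
\end{coro}

\begin{proof}
Both genera are equal to $\varphi(Y,-K_{Y/X_1};z)$.
\end{proof}

\begin{rema}
Let a finite group $G$ act effectively on a quasi-projective klt pair
$(M,\Delta)$, and let $G_1$ be a normal subgroup. Theorem \ref{theo:klt}
applies to $[M/G]\to[(M/G_1)/(G/G_1)]$. It shows that the contribution of each
conjugacy class of commuting pairs in $G/G_1$ is the sum of the contributions
of its commuting lifts to $G$. In particular the formula can be twisted by any
discrete torsion class of $G/G_1$.
\end{rema}

\section{Dependence on the resolution beyond the log terminal case}

We prove Theorem B. A log resolution is understood in the strict sense that
its exceptional locus is an snc divisor. Veys \cite{Ve3} found that the related
principal value integrals on surfaces are not birational invariants. Here we
need two models which resolve one and the same variety, with no boundary.

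Let $p_1,p_2,p_3,p_4\in\C^2$ and $u,v,h\in\C$ be coordinates on $\C^{11}$. Let
$\T^3$ act with the weights
\[ \begin{array}{c|c|c|c|c}
 p_1&p_2&p_3&p_4,\ u,\ v&h\\ \hline
 (1,0,0)&(0,1,0)&(0,0,1)&(0,1,1)&(1,1,1)
\end{array} \]
and put
\begin{align*}
 P_1&=\{p_2\neq0,\ (p_3,p_4,u,v)\neq0,\ (p_1,h)\neq0\}/\T^3,\\
 P_2&=\{p_1\neq0,\ p_3\neq0,\ (p_2,p_4,u,v,h)\neq0\}/\T^3 .
\end{align*}
Then $P_1$ is a $\PP^2$-bundle over a $\PP^5$-bundle over $\PP^1$, and $P_2$ is
a $\PP^6$-bundle over $\PP^1\times\PP^1$. The monomials of weight $H=(1,1,1)$
define morphisms
\[ \pi_k=[\,p_1\otimes p_2\otimes p_3:p_1\otimes(p_4,u,v):h\,]:P_k\to\PP^{16}. \]
Both restrict to the same embedding of the common open set $P^\circ$ on which
$p_1\otimes p_2\otimes p_3\neq0$.

Put $\delta_1=\det(p_1,p_2)$ and $\delta_2=\det(p_3,p_4)$. Let $\phi,\psi$ be
general quartic forms on $\PP^{16}$. Consider in $P_k$ the hypersurface
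\begin{equation}\label{eq:hyp}
 (\delta_1\delta_2)^4+\phi\,u^4+\psi\,v^4=0
\end{equation}
of weight $(4,8,8)$.

\subsection*{The two resolutions}
At a point of $P_k$ with $u=v=0$ we have $(p_1,p_2)\neq0$ and $(p_3,p_4)\neq0$.
So $\delta_1\delta_2uv=0$ is an snc divisor near such a point. Let
$\sigma_k:\tilde P_k\to P_k$ be the blow-up of $\{\delta_1=u=v=0\}$ followed by
the blow-up of the strict transform of $\{\delta_2=u=v=0\}$. Let $E_1,E_2$ be
the exceptional divisors, with equations $\epsilon_1,\epsilon_2$. Then
\[ \delta_j=\epsilon_j\delta_j',\qquad u=\epsilon_1\epsilon_2u',\qquad
 v=\epsilon_1\epsilon_2v', \]
and $\delta_1'\delta_2',u',v'$ have no common zero. The strict transform of
\eqref{eq:hyp} is
\[ Y_k=\{(\delta_1'\delta_2')^4+\phi\,u'^4+\psi\,v'^4=0\}. \]
It is a general member of a base point free linear system which defines a
birational map. By Bertini's theorem $Y_k$ is smooth and irreducible, and it
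is transversal to any given finite collection of smooth subvarieties.

The varieties $Y_1$ and $Y_2$ map birationally onto the same subvariety of
$\PP^{16}$. Let $X$ be its normalization, and $f_k:Y_k\to X$ the induced
morphisms. The divisors $E_j\cap Y_k$ are exceptional, since their images in
$P_k$ have dimension at most $5$. The sum of the weights of all coordinates
is $(3,7,7)$, so adjunction gives
\[ K_{Y_k}\sim-(3,7,7)+2(E_1+E_2)+(4,8,8)-4(E_1+E_2)=H-2(E_1+E_2). \]
Pushing forward, we see that $K_X\sim H$ is Cartier. Linearly equivalent
exceptional divisors are equal, so $K_{Y_k}=f_k^*K_X-2(E_1+E_2)$. Thus $E_1$
and $E_2$ have log discrepancy $-1$.

The complement of $P^\circ$ is $\{p_1=0\}\cup\{p_3=0\}$ in $P_1$, and it is
$\{p_2=0\}$ in $P_2$. At a point of one of these loci with $u=v=0$, the other
column of the relevant matrix is non-zero. So the locus is given there by
$\delta_j=s_j=0$, where $s_j$ is a further local coordinate, and its strict
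transform is $\{\delta_j'=s_j=0\}$. Hence the strict transforms are smooth of
codimension two, and they are transversal to each other and to $E_1+E_2$. The
same holds for their intersections with $Y_k$. Blow up these intersections to
get $Y_k'\to Y_k$. The new exceptional divisors have log discrepancy $2$.
Together with $E_1,E_2$ they form an snc divisor, outside of which $Y_k'\to X$
is an isomorphism onto an open set. So $Y_1'$ and $Y_2'$ are log resolutions
of $X$ with log discrepancies $-1$ and $2$.

\subsection*{The stringy Euler numbers}
Each of the last blow-ups replaces a point of its centre by $\PP^1$ and
introduces a factor $1/2$. So the stringy Euler number $e_k$ of $Y_k'$ is
$\sum_J(-1)^{|J|}\chi(Y_k\cap E_J^\circ)$, with $J\subset\{1,2\}$. It is the
integral over $P_k$, with respect to the Euler characteristic, of the
constructible function
\[ m(y)=\sum_J(-1)^{|J|}\chi\bigl(Y_k\cap E_J^\circ\cap\sigma_k^{-1}(y)\bigr). \]
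This function is supported on the hypersurface \eqref{eq:hyp}, whose points
are of three types.

(a) $y$ lies on neither centre. Then $m(y)=1$.

(b) $u=v=0$ and exactly one $\delta_j$ vanishes. The fibre in $Y_k$ is the
plane curve $\{w^4+\phi(y)u'^4+\psi(y)v'^4=0\}$, and it lies on one
exceptional divisor.

(c) $u=v=\delta_1=\delta_2=0$. The fibre of $\sigma_k$ consists of a plane in
$E_1\cap E_2$ and a plane minus a point in $E_1\setminus E_2$. If
$\phi(y)\psi(y)\neq0$, then $Y_k$ meets the first in a smooth quartic curve. It
meets the second in four lines through the missing point. In this case
$m(y)=-4-4=-8$.

In all cases $m(y)$ depends only on the type of $y$ and on the point
$\pi_k(y)$, and not on $k$. We compare the integrals of $m$ over the fibres of
$\pi_1$ and $\pi_2$. They agree over the image of $P^\circ$.

Next take a point of the image with $p_1\otimes p_2\otimes p_3=0$ and
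$p_1\otimes(p_4,u,v)\neq0$. Its fibre in $P_1$ is the line on which $p_3=0$ and
$[p_2]$ varies. Its fibre in $P_2$ is the line on which $p_2=0$ and $[p_3]$
varies. On both lines $\delta_1\delta_2=0$. If $(u,v)\neq0$, then either both
lines consist of points of type (a), or both miss the hypersurface. If
$u=v=0$, then $p_1$ and $p_4$ are non-zero, so each line has exactly one point
of type (c) and its other points are of type (b). The two integrals agree
again.

There remains the point $[0:0:1]$, where $\phi\psi\neq0$. Its fibre in $P_2$ is
\[ \{p_2=p_4=0,\ u=v=0\}=\PP^1\times\PP^1 , \]
and it consists of points of type (c). The integral is $4\cdot(-8)=-32$. The
fibre in $P_1$ is $\{p_1=0\}$, a $\PP^5$-bundle over $\PP^1$ on which
$\delta_1=0$. In each $\PP^5$ the hypersurface consists of four hyperplanes
through $\PP^3=\{u=v=0\}$. The points of type (a) form four copies of $\C^4$.
Those of type (c) form the smooth quadric $\{\delta_2=0\}\subset\PP^3$, of Euler
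characteristic $4$. Those of type (b) form its complement in $\PP^3$, of Euler
characteristic $0$. The integral is $2\,(4-32)=-56$. Therefore
\[ e_1-e_2=-24 . \]

By \eqref{eq:euler} the elliptic genera of the two resolutions are different.
So are their stringy $E$-functions, which specialize to $e_1$ and $e_2$. This
proves Theorem B. \qed

\begin{rema}
By Theorem \ref{theo:main}, every log resolution of $X$ which dominates both
$Y_1'$ and $Y_2'$ has a divisor of log discrepancy $0$. Thus the change of
variables formula holds for morphisms of pairs whenever its two sides are
defined, whereas in Theorem \ref{theo:klt} the positivity of the $d_i$ cannot
be weakened to $d_i\neq0$.
\end{rema}

\end{document}
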